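\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\subw}{\mathit{subw}}
\newcommand{\adw}{\mathit{adw}}
\newcommand{\entw}{\mathit{entw}}
\newcommand{\Jn}{\mathsf{Join}}
\newcommand{\Ent}{\mathsf{Ent}}
\newcommand{\DB}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Beating Submodular Width: Algorithms and Monotone Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study join polynomials, whose monomials list the solutions of a constraint satisfaction problem with hypergraph $H$ and at most $N$ tuples per relation. If $H$ has submodular width $k$, a solution can be found in time about $N^k$, while the known general lower bounds have exponent $\Omega(k^{1/4})$. We settle the question of whether the exponent has to be $\Omega(k)$: it does not. For every $\eps>0$ we construct a hypergraph for which the solutions can be counted in time $O(N^{\eps k})$, by building and evaluating a monotone formula.

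We also show that monotone computation never saves much more. For every hypergraph, monotone circuits need size $N^{\Omega(k/\sqrt{\log k})}$. The proof turns parse trees into tree decompositions and then shows that the adaptive width is $\Omega(k/\sqrt{\log k})$, which is optimal. The algorithm rests on a result about information inequalities: a polymatroid can violate a valid entropy inequality by an arbitrarily large factor.
\end{abstract}

\section{Introduction}

Four subjects meet in this paper: join evaluation, hypergraph width parameters, information inequalities, and monotone computation. We introduce them in turn and then state the question that connects them.

The first is \emph{join evaluation}. We fix a hypergraph $H$ and receive, for each hyperedge, a relation with at most $N$ tuples. We want to find or count the assignments to the vertices that satisfy all the relations. This is the evaluation of a join query, and it is also the constraint satisfaction problem with explicitly listed relations. Detecting a colored pattern in a graph with $N$ edges is the case of arity two.

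The second is \emph{width parameters}. For bounded arity, treewidth determines the exponent of $N$ up to a logarithmic factor, assuming the Exponential Time Hypothesis (ETH) \cite{Mar10}. For unbounded arity, Marx \cite{Mar13} introduced the submodular width $\subw(H)$ and gave an algorithm with exponent $O(\subw(H))$. The PANDA algorithm of Abo Khamis, Ngo and Suciu \cite{ANS17} finds a solution in time $N^{\subw(H)}$, up to logarithmic factors. This exponent is conditionally optimal for several families of queries \cite{FKZ23}, and fast matrix multiplication lowers it for some queries \cite{AHS25}. The general lower bound is much weaker: under ETH, Marx excludes exponents $o(\subw(H)^{1/4})$.

The third is \emph{information inequalities}. Submodular width is a maximum over polymatroids, which stand in for the entropies of a random solution. Zhang and Yeung \cite{ZY98} showed that entropies obey inequalities that some polymatroids violate. Maximizing over true entropies gives the entropic width \cite{ANS17}, and maximizing over modular functions gives the adaptive width \cite{Mar11}. Thus $\adw\le\entw\le\subw$, and Marx \cite{Mar13} proved $\subw=O(\adw^4)$. We know of no earlier hypergraph with $\entw<\subw$.

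The last is \emph{monotone computation}, where unconditional lower bounds are available. Komarath, Pandey and Rahul \cite{KPR20} showed that treewidth gives the exact monotone circuit exponent of graph homomorphism polynomials. Their idea is that every parse tree is a tree decomposition, and that a gate with a large bag serves few monomials. For hypergraphs, Fan, Koutris and Zhao \cite{FKZ24} showed that entropic width gives the circuit exponent over the tropical semiring. For factorised representations, Berkholz and Vinall-Smeeth \cite{BV25} proved a lower bound that is tight up to a constant in the exponent for bounded arity, and the bound $N^{\Omega(\subw^{1/4})}$ for unbounded arity.

So, for algorithms and for circuits alike, the exponent has been known to lie between $\subw^{1/4}$ and $\subw$. Is submodular width the right exponent up to a constant factor, as treewidth is for monotone circuits on graphs?

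\subsection{Our contributions}

The answer is no. Submodular width can be beaten by any constant factor, with no use of subtraction or fast matrix multiplication.

\begin{theorem}\label{thm:algo}
For every $\eps>0$ there is a hypergraph $H$ with the following property. Given a database of size at most $N$, one can construct a monotone formula for its join polynomial, and count its solutions, in time $O(N^{\eps\cdot\subw(H)})$.
\end{theorem}

On the other hand, the monotone exponent is always $\subw^{1-o(1)}$ or more.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ with the following property. For every hypergraph $H$ of submodular width $k$ and every $N$, there is a database of size at most $N$ such that every monotone circuit representing its join has at least $2^{-|V(H)|}N^{ck/\sqrt{\log(k+1)}}$ gates.
\end{theorem}

This lower bound comes from determining the largest possible gap between adaptive and submodular width.

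\begin{theorem}\label{thm:adw}
Every hypergraph of submodular width $k$ has adaptive width $\Omega(k/\sqrt{\log(k+1)})$. There are hypergraphs of arbitrarily large submodular width $k$ whose adaptive width is $O(k/\sqrt{\log k})$.
\end{theorem}

\begin{remark}
The saving in Theorem~\ref{thm:algo} grows extremely slowly with $\subw(H)$. We show that the worst-case ratio $\subw/\entw$ is unbounded and is $O(\sqrt{\log\subw})$, but we do not determine its growth. We also do not improve Marx's ETH lower bound for general algorithms.
\end{remark}

The results and their proofs have the following consequences.
\begin{itemize}
\item Taking $\eps=1,\frac12,\frac13,\dots$ gives a class of unbounded submodular width that is solvable in time $f(H)N^{o(\subw(H))}$. So the exponent $1/4$ in Marx's lower bound cannot be raised to $1$ unless ETH is false.
\item Entropic width differs from submodular width, by more than any constant factor (Remark~\ref{rem:entw}).
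\item There is no constant $g$ such that every polymatroid is within a factor $g$ of a scaled entropy function (Theorem~\ref{thm:gap}).
\end{itemize}

\subsection{Proof ideas}

For Theorem~\ref{thm:lower}, we run the parse tree argument of \cite{KPR20} with a different domain size for each vertex. This gives the lower bound $N^{\adw}$. If the adaptive width is small, the minimax theorem gives a \emph{random} balanced separator whose marginals have a small fractional cover. This separator defines an $\ell_1$ metric, and the metric has a small net. The structure theorem of Arora, Rao and Vazirani then finds two large sets that are far apart. Marx's highly connected sets forbid this when the submodular width is large.

The parse tree argument also shows where to look for Theorem~\ref{thm:algo}. It counts monomials, so it can certify only what true entropies allow. We therefore look for polymatroids that are far from all entropies. The V\'amos matroid violates the Zhang--Yeung inequality by a factor $34/33$. We compose this violation with itself along graphs of large girth, and the factors multiply. We then put many copies of the resulting gadget at each vertex of a hypercube. For the polymatroid, every balanced cut of the cube is expensive. For real data, an average coordinate cut is cheap. Each gadget is tiny compared with the cube, so an algorithm can solve it by brute force and find the cheap cuts.

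\paragraph{Comparison with previous techniques:}
Lemma~\ref{lem:parse} is the argument of \cite{KPR20}, which builds on \cite{JS82}. A more general bound appears in \cite{FKZ24}, and we include a proof only for completeness. We use Marx's highly connected sets as a black box, and replace his embedding step, where the fourth root is lost.

The Zhang--Yeung inequality was used in \cite{ANS17} to separate entropic and polymatroid size bounds for disjunctive Datalog rules. Disjoint copies of such an example increase the difference of the two bounds but not their ratio, and they do not by themselves separate the widths. Amplifying a constant gap by composition is familiar from index coding \cite{BKL11}. Our polymatroid combines amalgams over modular restrictions \cite{PT82}, a predimension in the style of \cite{Hru93}, and the truncation of a locally sparse structure as in \cite{BH11}. Lemma~\ref{lem:partition} is a variant of the partitions in \cite{ANSTV07}, and Lemma~\ref{lem:iso} handles deleted cube vertices as in \cite{KP20}.

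\paragraph{Organization of the paper:}
Section~\ref{sec:prelim} contains the definitions and the results we quote. Section~\ref{sec:ckt} proves Theorems~\ref{thm:lower} and~\ref{thm:adw} and constructs the gadgets. Section~\ref{sec:algo} proves Theorem~\ref{thm:algo}.

Throughout, hyperedges are nonempty and every vertex lies in a hyperedge. Logarithms are binary. Constants hidden in bounds that involve $N$ may depend on $H$, and all other hidden constants are absolute.

\section{Preliminaries}\label{sec:prelim}

Two vertices of $H$ are \emph{adjacent} if some hyperedge contains both. Paths and components refer to this adjacency graph, and $H-X$ is that graph with the set $X$ deleted.

\begin{definition}
A \emph{database} $\DB$ for $H$ gives, for each hyperedge $e$, a finite set $R_e$ of assignments to $e$. Its \emph{size} is $\max_e|R_e|$. A \emph{solution} is an assignment $\phi$ to $V(H)$ with $\phi|_e\in R_e$ for all $e$. The \emph{join polynomial} is
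\[
\Jn_{H,\DB}=\sum_{\phi\text{ a solution}}\ \prod_{e\in E(H)}x_{e,\phi|_e}.
\]
\end{definition}

\begin{definition}
A \emph{monotone circuit} has input gates labeled by variables or nonnegative constants, and $+$ and $\times$ gates of fan-in two. It is a \emph{formula} if it is a tree. It \emph{represents} the join if its output has the same monomials as $\Jn_{H,\DB}$, with arbitrary positive coefficients. A \emph{parse tree} is obtained by unfolding the circuit from the output, keeping one child of each $+$ gate and both children of each $\times$ gate. We discard parse trees that contain the constant $0$.
\end{definition}

Since nothing cancels, the monomials of the output are exactly the monomials of the parse trees.

\begin{definition}
A \emph{tree decomposition} of $H$ is a tree with a \emph{bag} of vertices at each node, such that every hyperedge lies in a bag and the bags containing any one vertex form a subtree. The \emph{$h$-width} of $H$, for a set function $h$, is the minimum over tree decompositions of the maximum of $h$ on a bag.

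A \emph{polymatroid} is a monotone submodular function $h$ with $h(\emptyset)=0$. It is \emph{edge-dominated} if $h(e)\le1$ for all hyperedges $e$. The \emph{submodular width} $\subw(H)$ is the largest $h$-width over edge-dominated polymatroids. The \emph{adaptive width} $\adw(H)$ allows only modular ones, $h(X)=\sum_{v\in X}h(v)$, which are called \emph{fractional independent sets}. The \emph{entropic width} $\entw(H)$ is the supremum over those that are multiples of entropy functions.
\end{definition}

Given finitely valued random variables indexed by a set, $\Ent(X)$ is the joint entropy of those indexed by $X$. For $\gamma:E(H)\to\mathbb R_{\ge0}$ and a set of vertices $P$, we write $\gamma[P]$ for the total weight of the hyperedges that meet $P$. We call $\gamma$ a \emph{fractional $(A,B)$-separator} if $\gamma[P]\ge1$ for every path $P$ from $A$ to $B$. Its \emph{weight} is $\sum_e\gamma(e)$.

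We use the following known results. The first is folklore.

\begin{fact}\label{fact:td}
In a tree decomposition $\TT$, every set of pairwise adjacent vertices lies in a bag. If the node $z$ has bag $X$, then each component of $H-X$ appears in only one component of $\TT-z$. For any nonnegative node weights, some node $z$ leaves at most half of the weight in each component of $\TT-z$. Consequently, for any nonnegative vertex weights, some bag $X$ leaves at most half of the weight in each component of $H-X$.
\end{fact}

\begin{fact}[{\cite[Theorem 5.1]{Mar13}}]\label{fact:marx}
There is a constant $\lambda>0$ such that every $H$ has a fractional independent set $\mu$ and a set $W$ with $\mu(W)\ge\frac23\subw(H)-2$ and the following property. For all disjoint $A,B\subseteq W$, every fractional $(A,B)$-separator has weight at least $\lambda\min\{\mu(A),\mu(B)\}$.
\end{fact}

\begin{fact}[{\cite[Theorem 1]{ARV09}}]\label{fact:arv}
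There are constants $\kappa>0$ and $0<\beta\le1/20$ with the following property. Let $\xi_1,\dots,\xi_m$ be $\pm1$-valued random variables with $\sum_{i,j}\Pr[\xi_i\ne\xi_j]\ge m^2/10$. Then there are sets $I,I'\subseteq[m]$, each of size at least $\kappa m$, with $\Pr[\xi_i\ne\xi_j]\ge\beta/\sqrt{\log m}$ for all $i\in I$ and $j\in I'$.
\end{fact}

This is the special case of the theorem for unit $\ell_2^2$ representations in which the vectors are the $\xi_i$, so that $\|\xi_i-\xi_j\|^2=4\Pr[\xi_i\neq\xi_j]$.

\begin{fact}[\cite{Tal93}]\label{fact:tal}
There is a constant $c_0>0$ with the following property. If $A\subseteq\{0,1\}^d$ has density $p$, and $n(u)$ is the number of neighbors of $u$ outside $A$, then $\sum_{u\in A}\sqrt{n(u)}\ge c_0\,p(1-p)2^d$.
\end{fact}

\begin{fact}[\cite{ZY98}]\label{fact:zy}
All finitely valued random variables $A,B,C,D$ satisfy
\begin{multline*}
\Ent(A)+2\Ent(C)+2\Ent(D)+\Ent(AB)+4\Ent(ACD)+\Ent(BCD)\\
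\le 3\Ent(AC)+3\Ent(AD)+3\Ent(CD)+\Ent(BC)+\Ent(BD).
\end{multline*}
\end{fact}

This is the expanded form of $2I(C;D)\le I(A;B)+I(A;CD)+3I(C;D|A)+I(C;D|B)$.

\begin{fact}[\cite{FLSUW95}]\label{fact:girth}
For all $a,a'\ge2$ there are finite simple bipartite graphs of arbitrarily large girth with all degrees equal to $a$ on one side and $a'$ on the other.
\end{fact}

\section{Algebraic complexity of join polynomials}\label{sec:ckt}

We start with the lower bound. The first step asks how many monomials one gate can serve.

\begin{lemma}\label{lem:parse}
For every $H$ and $N$ there is a database of size at most $N$ such that every monotone circuit representing its join has at least $2^{-|V(H)|}N^{\adw(H)}$ gates.
\end{lemma}
\begin{proof}
Let $\nu$ be a fractional independent set attaining $\adw(H)$. Give the vertex $v$ a domain of size $n_v=\lfloor N^{\nu(v)}\rfloor\ge N^{\nu(v)}/2$, and let each $R_e$ contain all assignments to $e$. Then $|R_e|\le N$, and every assignment is a solution.

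Let $\TT$ be a parse tree for the monomial of $\phi$. Each hyperedge labels exactly one leaf. Put $v$ in the bags of the smallest subtree containing all leaves whose hyperedges contain $v$. This is a tree decomposition, so some node has a bag of $\nu$-weight at least $\adw(H)$.

For a node $z$, let $\partial z$ be the set of vertices that occur both in a hyperedge below $z$ and in a hyperedge not below $z$. Suppose the gate at $z$ also occurs in a parse tree for $\phi'$. Replace the subtree at $z$ by the subtree at that occurrence. The result is a parse tree, so its monomial belongs to a solution $\psi$. Each hyperedge occurs once in this monomial, so the two subtrees use the same hyperedges. Hence $\phi=\psi=\phi'$ on $\partial z$.

In fact $\phi$ and $\phi'$ agree on the whole bag of $z$. At a $+$ gate the bag is $\partial z$. At a $\times$ gate it is contained in $\partial z_1\cup\partial z_2$ for the children $z_1,z_2$, whose gates occur in both parse trees. At an input $x_{e,\phi|_e}$ the bag is $e$, and at a constant it is empty.

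So every solution has a parse tree containing a gate that occurs in parse trees of at most a $2^{|V(H)|}N^{-\adw(H)}$ fraction of all solutions. The bound follows.
\end{proof}

Theorem~\ref{thm:lower} follows from Lemma~\ref{lem:parse} and the next theorem.

\begin{theorem}[Theorem~\ref{thm:adw}, first part, restated]
If $\subw(H)=k$, then $\adw(H)=\Omega(k/\sqrt{\log(k+1)})$.
\end{theorem}
\begin{proof}
Take $\mu$ and $W$ from Fact~\ref{fact:marx}, and set $\mu$ to zero outside $W$. Write $w=\mu(W)$ and $\alpha=\adw(H)$. Since $\alpha\ge1$, it suffices to prove $\alpha=\Omega(w/\sqrt{\log w})$ when $w$ exceeds a large constant. We may assume $\alpha\le w$. Put
\[
r=\frac{\beta}{13\sqrt{\log w}}\le\frac1{260}.
\]
We will find $\gamma$ of weight at most $\alpha$ and disjoint $A,B\subseteq W$, each of $\mu$-weight $\Omega(w)$, such that $\gamma[P]\ge r$ for every path $P$ from $A$ to $B$. Then $\gamma/r$ is a fractional separator, and Fact~\ref{fact:marx} gives $\alpha/r=\Omega(w)$, as required.

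\emph{Step 1: a random separator.} Call $X$ \emph{balanced} if every component of $H-X$ has $\mu$-weight at most $w/2$. By Fact~\ref{fact:td}, for every fractional independent set $\nu$ there is a balanced $X$ with $\nu(X)\le\alpha$. By the minimax theorem, there is a random balanced $X$ with $\sum_v\nu(v)\Pr[v\in X]\le\alpha$ for all such $\nu$. By linear programming duality, there is $\gamma\ge0$ of weight at most $\alpha$ with
\[
\Pr[v\in X]\le\gamma[\{v\}]\qquad\text{for all }v.
\]
The \emph{parts} of a set $X$ are the components of $H-X$ and the singletons of $X$. Draw $X$ and give its parts independent uniform signs. Let $\xi_v$ be the sign of $v$, and define the pseudometric $\Delta(u,v)=\Pr[\xi_u\ne\xi_v]$. We claim that
\begin{equation}\label{eq:path}
\Delta(u,v)\le\gamma[P]\qquad\text{for every path $P$ from $u$ to $v$.}
\end{equation}
We may take $P$ to be induced, so that each hyperedge contains at most two of its vertices. If $X$ misses $P$, then $\xi_u=\xi_v$. Hence $\Delta(u,v)\le\frac12\sum_{z\in P}\gamma[\{z\}]\le\gamma[P]$.

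\emph{Step 2: heavy vertices.} Let $Z=\{v:\gamma[\{v\}]\ge r\}$. Suppose every part of $Z$ has $\mu$-weight at most $3w/4$. Then the parts can be divided into two groups of weight at least $w/8$ each. Every path between the groups meets $Z$, so their intersections with $W$ serve as $A$ and $B$.

Otherwise some part $C$ has $\mu(C)>3w/4$. Since $\mu(v)\le1$ for all $v$, this part is a component of $H-Z$. Draw $u,v$ independently from $C$ in proportion to $\mu$. For every balanced $X$, they lie in the same part of $X$ with probability at most $(w/2)/(3w/4)=2/3$. So the expectation of $\Delta(u,v)$ is at least $1/6$.

\emph{Step 3: a small net.} Let $v_1,\dots,v_n$ be a maximal subset of $C$ with pairwise distances at least $4r$. We claim that $n\le w/r$. This is clear if $n=1$. Otherwise take, for each $i$, a path inside $C$ from $v_i$ to another net point. By \eqref{eq:path} it has a shortest initial segment $P_i$ with $\gamma[P_i]\ge r$. Since $C$ avoids $Z$, we have $\gamma[P_i]<2r$. No hyperedge meets both $P_i$ and $P_j$ for $i\ne j$, because \eqref{eq:path} would then give $\Delta(v_i,v_j)<4r$. Hence $nr\le\alpha\le w$.

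\emph{Step 4: two distant sets.} Map each vertex of $C$ to a net point at distance less than $4r$. Let $p_i$ be the fraction of $\mu(C)$ mapped to $v_i$. Then $\sum_{i,j}p_ip_j\Delta(v_i,v_j)\ge1/6-8r$. Form a list in which $v_i$ appears $\lfloor100np_i\rfloor$ times. Its length $m$ lies between $99n$ and $100n$. The rounding loses a total mass of at most $1/100$, so the distances over ordered pairs of entries sum to at least
\[
(100n)^2\left(\tfrac16-8r-\tfrac2{100}\right)\ge m^2/10.
\]
For large $w$ we have $m\le100w/r\le w^2$. Fact~\ref{fact:arv} gives sets $I,I'$ of entries at distance at least $\beta/\sqrt{2\log w}\ge9r$ from each other.

Let $A$ and $B$ consist of the vertices of $W\cap C$ whose net points occur in $I$ and in $I'$, respectively. Then $\mu(A)\ge\mu(C)|I|/(100n)\ge\kappa w/2$, and likewise for $B$. Their distance is at least $9r-8r=r$. So they are disjoint, and \eqref{eq:path} gives $\gamma[P]\ge r$ for every path between them.
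\end{proof}

We now turn to upper bounds. Both of our examples have the following shape.

\begin{definition}
Let $G$ be a hypergraph on a set $K$ in which every two vertices are adjacent, and let $P_1,\dots,P_d\subseteq K$ be sets called \emph{ports}. The \emph{cube hypergraph} of $G$ has vertex set $\{0,1\}^d\times K$. It has a copy of $G$ on each \emph{block} $\{u\}\times K$. Whenever $u$ and $u'$ differ exactly in coordinate $i$, it also has the \emph{links} $\{(u,p),(u',p')\}$ for all $p,p'\in P_i$. For a set of vertices $X$, we write $J_u(X)=\{i:\{u\}\times P_i\subseteq X\}$.
\end{definition}

\begin{lemma}\label{lem:iso}
There is a constant $c_1>0$ such that every tree decomposition of a cube hypergraph has a bag $X$ with $\sum_u\min\{|J_u(X)|,\sqrt d\}\ge c_12^d$.
\end{lemma}
\begin{proof}
Using Fact~\ref{fact:td}, assign each block to a node whose bag contains it. Choose a node $z$ such that each component of $\TT-z$ receives at most half of the blocks. Let $X$ be its bag, write $J_u=J_u(X)$, and let $W=\{u:|J_u|\ge\sqrt d\}$. Blocks assigned to $z$ belong to $W$. If $|W|\ge2^d/4$, we are done.

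Otherwise, classify the points outside $W$ by their component of $\TT-z$. There are more than $\frac34 2^d$ such points, and each class has at most $\frac12 2^d$. So the classes can be grouped into two sets $A$ and $B$, each of size at least $2^d/8$.

Suppose $u\in A$ and $u'\in B$ differ exactly in coordinate $i$. Then $i\in J_u$ or $i\in J_{u'}$. If not, a link outside $X$ would join vertices that appear in different components of $\TT-z$. So at most $\sum_{u\notin W}|J_u|$ cube edges join $A$ to $B$. Fact~\ref{fact:tal} for the set $A\cup W$ gives
\[
\frac{c_0}{64}\,2^d\le\sqrt d\,|W|+\sum_{u\notin W}|J_u|=\sum_u\min\{|J_u|,\sqrt d\}.\qedhere
\]
\end{proof}

A \emph{splitting} is a binary tree of subcubes with root $\{0,1\}^d$. Each subcube $Q$ of positive dimension is cut into two halves $Q_0,Q_1$ along a free coordinate $i(Q)$, and we put $C_Q=Q\times P_{i(Q)}$. For a leaf $Q=\{u\}$, we let $C_Q$ be the block of $u$.

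Give $Q$ the bag $\bigcup_{Q'\supseteq Q}C_{Q'}$, where $Q'$ ranges over $Q$ and its ancestors. This is a tree decomposition. Each block lies in a leaf bag, and each link lies in $C_Q$ for the subcube $Q$ whose cut separates its ends. A vertex $(u,p)$ lies in $C_Q$ only for subcubes on the path to the leaf $\{u\}$, so the bags containing it form the subtree below the first such $Q$.

\begin{lemma}\label{lem:split}
Let $\omega(u,i)\ge0$ satisfy $\sum_i\omega(u,i)\le\Lambda$ for every $u$. There is a splitting in which the quantities $\sum_{u\in Q}\omega(u,i(Q))$, summed over the inner nodes $Q$ of any root-to-leaf path, total at most $4\Lambda2^d/d$.
\end{lemma}
\begin{proof}
In a subcube of dimension $m$, choose the cheapest of the $m$ free coordinates. It costs at most $\Lambda2^m/m$. Finally, $\sum_{m=1}^d2^m/m\le4\cdot2^d/d$ by induction on $d$.
\end{proof}

\begin{theorem}[Theorem~\ref{thm:adw}, second part, restated]
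There are hypergraphs of arbitrarily large submodular width $k$ with adaptive width $O(k/\sqrt{\log k})$.
\end{theorem}
\begin{proof}
Take the cube hypergraph in which $G$ is the single hyperedge $K=[d]$ and $P_i=\{i\}$. The function $\frac1{2\sqrt d}\sum_u\min\{|J_u(X)|,\sqrt d\}$ is an edge-dominated polymatroid, so Lemma~\ref{lem:iso} gives $k=\Omega(2^d/\sqrt d)$. Also $k\le2^d$, since the blocks cover all vertices. For a fractional independent set $\nu$, apply Lemma~\ref{lem:split} with $\omega(u,i)=\nu(u,i)$ and $\Lambda=1$. All bags have weight at most $4\cdot2^d/d+1=O(k/\sqrt{\log k})$.
\end{proof}

In this example the polymatroid is beaten only by modular functions. To beat it with every database, we need polymatroids that are far from all entropy functions.

\begin{definition}
A \emph{gadget} is a finite set $U$ with two nonempty lists of subsets, the \emph{sources} $S_1,\dots,S_a$ and the \emph{targets} $T_1,\dots,T_b$, such that all finitely valued random variables indexed by $U$ satisfy
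\[
\sum_{j=1}^b\Ent(T_j)\le\sum_{i=1}^a\Ent(S_i).
\]
Repetitions in the lists are allowed. The gadget has \emph{gap} $g$ if there are a polymatroid $h$ on $U$ and numbers $s,t>0$ with $h(S_i)\le s$ for all $i$, $h(T_j)\ge t$ for all $j$, and $bt\ge g\cdot as$.
\end{definition}

\begin{lemma}\label{lem:vamos}
There is a gadget on the ground set $M$ of a matroid, with $22$ sources $F_1,\dots,F_{22}$ of rank $3$ and $17$ targets $I_1,\dots,I_{17}$ that are independent sets of size $4$.
\end{lemma}
\begin{proof}
The V\'amos matroid consists of four disjoint pairs $A,B,C,D$. A set $X$ has rank $\min\{|X|,4\}$, except that the five sets $AC$, $AD$, $BC$, $BD$, $CD$ have rank $3$. Apply Fact~\ref{fact:zy} to the four pairs. Fix $c\in C$ and $c'\in D$. On the left side, replace $ACD$ by $A\cup\{c,c'\}$ and $BCD$ by $B\cup\{c,c'\}$, which can only decrease it. Counting multiplicities, the left side now has six independent sets of size $4$ and five of size $2$. The right side has eleven sets of rank $3$.

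Take the direct sum of two copies and add the two inequalities. By subadditivity of entropy, we may merge each set of size $2$ with its twin in the other copy. This leaves $12+5=17$ targets.
\end{proof}

\begin{theorem}\label{thm:gap}
For every $g$ there is a gadget with gap $g$.
\end{theorem}
\begin{proof}
A one-element set, listed twice as a source and twice as a target, has gap $1$. We show how to turn a gadget with gap $g$ and at least two sources into one with gap $1.02g$ and at least two sources.

Let $U,S_i,T_j,h,s,t$ describe the given gadget. We may assume $h(S_i)=s$ for all $i$. To arrange this, add a new private element to each $S_i$, and extend $h$ by a direct sum in which that element has the missing weight. Put
\[
\eta=\frac{s}{6800(|U|+1)},\qquad m=\frac{4t}{\eta}.
\]
By Fact~\ref{fact:girth}, there is a simple bipartite graph $\Gamma$ of girth greater than $2m$, with sides $\mathcal L$ of degree $17$ and $\mathcal R$ of degree $a$. Thus $17|\mathcal L|=a|\mathcal R|$. Number the edges at each $x\in\mathcal L$ by $[17]$ and at each $y\in\mathcal R$ by $[a]$.

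\emph{The new gadget.} Its ground set is $U'=\mathcal R\times[4]\times U$, so each $y\in\mathcal R$ carries four copies of $U$. We also use a set $Z=E(\Gamma)\times[4]$ of auxiliary \emph{connectors}. Let $e=xy$ have number $j$ at $x$ and number $i$ at $y$. We say that the connector $z=(e,p)$ is \emph{at} $x$ and at $y$, and we define
\[
\pi(z)=\text{the $p$th element of }I_j,\qquad S(z)=\{y\}\times\{p\}\times S_i.
\]
The new sources and targets are
\begin{align*}
S'_{x,l}&=\bigcup\{S(z):z\text{ is at }x,\ \pi(z)\in F_l\}&&(x\in\mathcal L,\ l\in[22]),\\
T'_{y,j}&=\{y\}\times[4]\times T_j&&(y\in\mathcal R,\ j\in[b]).
\end{align*}

\emph{The entropy inequality.} Consider random variables indexed by $U'$, and write $S(e)=\bigcup_pS(e,p)$. At $y\in\mathcal R$, regard the four copies of each element of $U$ as one random variable. The given gadget yields
\[
\sum_j\Ent(T'_{y,j})\le\sum_{e\ni y}\Ent(S(e)).
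\]
At $x\in\mathcal L$, associate with each $f\in M$ the tuple of all variables in the sets $S(z)$ with $z$ at $x$ and $\pi(z)=f$. The variables associated with $I_j$ include $S(e)$ for the $j$th edge $e$ at $x$. Lemma~\ref{lem:vamos} therefore yields
\[
\sum_{e\ni x}\Ent(S(e))\le\sum_l\Ent(S'_{x,l}).
\]
Summing over $y$ and over $x$ shows that we have a gadget.

\emph{A locally nonnegative function.} Let $\rho$ be the rank function of the matroid. For $Y\subseteq U'\cup Z$, let $\overline Y\subseteq U'$ be the union of $Y\cap U'$ and the sets $S(z)$ for $z\in Y\cap Z$. Define
\begin{align*}
f_x(Y)&=s\cdot\rho\bigl(\{\pi(z):z\in Y\cap Z\text{ is at }x\}\bigr)&&(x\in\mathcal L),\\
f_y(Y)&=\sum_{p=1}^4h\bigl(\{v:(y,p,v)\in\overline Y\}\bigr)&&(y\in\mathcal R),\\
\delta(Y)&=\sum_{u\in\mathcal L\cup\mathcal R}f_u(Y)-s|Y\cap Z|+\eta|Y|.
\end{align*}
Each $f_u$ is a polymatroid, and the other two terms are modular. So $\delta$ is submodular, and $\delta(\emptyset)=0$.

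Let $Y_e$ be the set of connectors of $Y$ on the edge $e=xy$. Since $I_j$ is independent and $h(S_i)=s$, we have $f_x(Y_e)=f_y(Y_e)=s|Y_e|$. We claim that
\begin{equation}\label{eq:local}
\delta(Y)\ge f_u(Y)+\eta|Y|\qquad\text{for every node $u$, whenever }|Y|\le2m.
\end{equation}
By the girth bound, the edges with $Y_e\ne\emptyset$ form a forest. Root its trees so that $u$ is not a child. Charge $s|Y_e|$ to the child endpoint $u'$ of $e$. Each node is charged at most once, $u$ is not charged, and $f_{u'}(Y)\ge f_{u'}(Y_e)=s|Y_e|$. This proves \eqref{eq:local}.\emph{The new polymatroid.} For $X\subseteq U'$, put
\[
h'(X)=\min\Bigl(\{4t\}\cup\{\delta(Y):X\subseteq Y\subseteq U'\cup Z,\ |Y|\le m\}\Bigr).
\]
This function is monotone, and $h'(\emptyset)=0$ by \eqref{eq:local}. Moreover,
\begin{equation}\label{eq:double}
h'(X)\le\delta(Y)\qquad\text{whenever }X\subseteq Y\text{ and }|Y|\le2m,
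\end{equation}
because $m<|Y|\le2m$ implies $\delta(Y)\ge\eta|Y|>4t$.

To check submodularity, take $X_1,X_2\subseteq U'$. If one of them has value $4t$, the inequality follows from monotonicity and $h'\le4t$. Otherwise let $Y_1,Y_2$ attain the two minima. Their union and intersection have size at most $2m$, so \eqref{eq:double} gives
\[
h'(X_1\cup X_2)+h'(X_1\cap X_2)\le\delta(Y_1\cup Y_2)+\delta(Y_1\cap Y_2)\le\delta(Y_1)+\delta(Y_2)=h'(X_1)+h'(X_2).
\]

\emph{The new gap.} If $Y\supseteq T'_{y,j}$ and $|Y|\le m$, then \eqref{eq:local} gives $\delta(Y)\ge f_y(Y)\ge4t$. So $h'(T'_{y,j})=4t$.

For a source $S'_{x,l}$, let $Y$ be this source together with the connectors that define it. There are $68$ connectors at $x$, so $|Y|\le68(|U|+1)$ and $\eta|Y|\le s/100$. We have $f_x(Y)\le3s$, and $f_y(Y)=s|Y_{xy}|$ for each neighbor $y$ of $x$. All other $f_u(Y)$ are zero. Hence $\delta(Y)\le3.01s$. If $|Y|\le m$, this bounds $h'(S'_{x,l})$. If $|Y|>m$, then $h'(S'_{x,l})\le4t<\eta|Y|\le s/100$. In both cases $h'(S'_{x,l})\le3.01s$.

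There are $b|\mathcal R|$ targets and $22|\mathcal L|$ sources, and
\[
\frac{b|\mathcal R|\cdot4t}{22|\mathcal L|\cdot3.01s}=\frac{68}{66.22}\cdot\frac{bt}{as}\ge1.02g.\qedhere
\]
\end{proof}

\section{Algorithms}\label{sec:algo}

In this section we turn Theorem~\ref{thm:gap} into an algorithm. We first convert an entropy bound into a bound on the sizes of projections. We write $R[P]$ for the projection of a set of assignments $R$ to $P$.

\begin{lemma}\label{lem:partition}
Let $R$ be a nonempty finite set of assignments to $K$, let $P_1,\dots,P_d\subseteq K$, and let $\Lambda$ be a positive integer. Suppose every random element of $R$ satisfies $\sum_i\Ent(P_i)\le\Lambda$. Then $R$ can be partitioned into $O\bigl((\Lambda+1)(1+\log|R|)^{d+1}\bigr)$ sets $R'$, each with $\sum_i\log|R'[P_i]|\le\Lambda+d+1$. Each set is found by sorting $R$ a constant number of times, for fixed $d$.
\end{lemma}
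\begin{proof}
Let $R_0$ be the set of assignments not yet placed. For $\phi\in R_0$, let $p_i(\phi)$ be the fraction of $R_0$ that agrees with $\phi$ on $P_i$, and let $\ell_i(\phi)=\lfloor\log(1/p_i(\phi))\rfloor$. For uniform $\phi\in R_0$, the expectation of $\sum_i\ell_i(\phi)$ is at most $\sum_i\Ent(P_i)\le\Lambda$. By Markov's inequality, at least a $1/(\Lambda+1)$ fraction of $R_0$ has $\sum_i\ell_i\le\Lambda+1$.

Group these assignments by the vector $(\ell_1,\dots,\ell_d)$, which takes at most $(1+\log|R|)^d$ values. Let $R'$ be the largest group. Each element of $R'[P_i]$ has probability more than $2^{-\ell_i-1}$, so $\log|R'[P_i]|\le\ell_i+1$. Remove $R'$ and repeat. Each round removes at least a $1/((\Lambda+1)(1+\log|R|)^d)$ fraction of what remains, which bounds the number of rounds.
\end{proof}

\begin{theorem}[Theorem~\ref{thm:algo} restated]
For every $\eps>0$ there is a hypergraph $H$ for which, given $\DB$ of size at most $N$, one can construct a monotone formula for $\Jn_{H,\DB}$ and count the solutions in time $O(N^{\eps\cdot\subw(H)})$.
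\end{theorem}
\begin{proof}
Take a gadget with gap $g=40/(c_1\eps)$, and scale its polymatroid $h$ so that $s=1$. Thus $bt\ge ga$. Every element of a target lies in a source, since otherwise a single random bit would violate the gadget inequality. So we may assume that the sources cover $U$. In particular, $h(\{v\})\le1$ for all $v\in U$.

\emph{The hypergraph.} Put $d=b^2$ and $K=[d]^b\times U$. So $K$ has one copy of $U$ for each sequence $\sigma\in[d]^b$. In that copy, we assign the target $T_j$ to port $\sigma_j$:
\[
P_i=\bigcup\bigl\{\{\sigma\}\times T_j:\sigma_j=i\bigr\}.
\]
Let $G$ have as hyperedges all nonempty sets $\{\sigma\}\times S_l$ and all pairs of elements of $K$. Let $H$ be its cube hypergraph. Write
\[
q=ad^b,\qquad L=tbd^{b-1}\ge gq/d.
\]

\emph{Its submodular width.} Let $\hat h$ be one half of the direct sum of copies of $h$, one for each pair $(u,\sigma)$. It is edge-dominated, since every hyperedge is a source or a pair. For a set $X$, the copy $(u,\sigma)$ contributes at least $t/2$ if some entry of $\sigma$ lies in $J_u=J_u(X)$. The fraction of such $\sigma$ is $1-(1-|J_u|/d)^b\ge\frac12\min\{1,b|J_u|/d\}$. Since $d/b=\sqrt d$, we get
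\[
\hat h(X)\ge\frac L4\sum_u\min\{|J_u|,\sqrt d\}.
\]
Lemma~\ref{lem:iso} now gives $\subw(H)\ge c_1L2^d/4$. By the choice of $g$,
\begin{equation}\label{eq:exp}
\frac{5q2^d}{d}\le\frac{5L2^d}{g}\le\frac\eps2\,\subw(H).
\end{equation}

\emph{Partitioning the blocks.} Let $N\ge2$. For each $u$, compute the set $R_u$ of assignments to the block of $u$ that satisfy all relations inside the block. At most $q$ source hyperedges cover the block, so brute force examines at most $N^q$ candidates. If some $R_u$ is empty, the polynomial is zero. Otherwise, for any random element of $R_u$, subadditivity and the gadget inequality give
\begin{equation}\label{eq:ports}
\sum_{i=1}^d\Ent(P_i)\le\sum_\sigma\sum_{j=1}^b\Ent(\{\sigma\}\times T_j)\le\sum_\sigma\sum_{l=1}^a\Ent(\{\sigma\}\times S_l)\le q\log N.
\end{equation}
Apply Lemma~\ref{lem:partition} to each $R_u$ with $\Lambda=q\lceil\log N\rceil$. There are $(\log N)^{O(1)}$ ways to choose one part $R'_u$ for every $u$, and each solution belongs to exactly one choice. We build a formula for each choice and add the results.

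\emph{The formula for one choice.} Apply Lemma~\ref{lem:split} with $\omega(u,i)=\log|R'_u[P_i]|$ and the bound $\Lambda+d+1$. For a node $Q$ of the resulting splitting, let $\phi$ be an assignment to the sets $C_{Q'}$ of its proper ancestors. If $Q$ is an inner node, let $E_Q$ be the set of links between $Q_0$ and $Q_1$, and define
\[
\Phi(Q,\phi)=\sum_\psi\Bigl(\prod_{e\in E_Q}x_{e,\psi|_e}\Bigr)\,\Phi(Q_0,\phi\cup\psi)\,\Phi(Q_1,\phi\cup\psi).
\]
Here $\psi$ ranges over the assignments to $C_Q$ that agree with $\phi$ on common vertices, satisfy the relations of $E_Q$, and restrict to an element of $R'_u[P_{i(Q)}]$ for each $u\in Q$. For a leaf, define
\[
\Phi(\{u\},\phi)=\sum_\psi\ \prod_{e\subseteq\{u\}\times K}x_{e,\psi|_e},
\]
where $\psi$ ranges over the elements of $R'_u$ that agree with $\phi$.

A term in the expansion of $\Phi(\{0,1\}^d,\emptyset)$ chooses one $\psi$ at every node. A vertex $(u,p)$ is assigned only on the path to the leaf $\{u\}$, so all these choices are restrictions of one global assignment. That assignment lies in every $R'_u$ and satisfies all links. Conversely, each such assignment determines exactly one term. Every hyperedge contributes its variable at exactly one node. So the formula computes exactly the sum of the monomials of the solutions that belong to this choice.

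\emph{Size and time.} Along any root-to-leaf path, the number of candidate sequences of assignments $\psi$ is at most
\[
2^{4(\Lambda+d+1)2^d/d}\cdot N^q=O\bigl(N^{5q2^d/d}\bigr),
\]
by Lemma~\ref{lem:split} and $|R_u|\le N^q$. The splitting has fewer than $2^{d+1}$ nodes, so this also bounds the size of the formula. We construct it by listing the candidates and testing the conditions above. By \eqref{eq:exp}, the total time is $N^{(\eps/2)\subw(H)}(\log N)^{O(1)}=O(N^{\eps\cdot\subw(H)})$. Setting every variable to $1$ counts the solutions within the same bound.
\end{proof}

\begin{remark}\label{rem:entw}
The same hypergraph separates the widths. If an edge-dominated $h^*$ is a multiple of an entropy function, then the computation in \eqref{eq:ports} gives $\sum_ih^*(\{u\}\times P_i)\le q$ for every $u$. Each block also has value at most $q$. Lemma~\ref{lem:split} and \eqref{eq:exp} give $\entw(H)\le5q2^d/d\le\eps\cdot\subw(H)$. Moreover, $\subw(H)\ge c_1g/4$ grows without bound as $\eps\to0$, and $H$ is computable from a rational $\eps$.
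\end{remark}

\end{document}
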